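\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\title{The Donaldson-Thomas theory of $K3\times E$ in all ranks via wall-crossing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\renewcommand{\O}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\DT}{\mathsf{DT}}
\newcommand{\Ig}{\mathsf{I}}
\newcommand{\Err}{\mathsf{Err}}
\newcommand{\Stab}{\operatorname{Stab}^{\dagger}}
\newcommand{\Hom}{\operatorname{Hom}}
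\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\begin{abstract}
The curve counts of $S\times E$, where $S$ is a $K3$ surface and $E$ an elliptic curve, are known to be governed by the Igusa cusp form $\chi_{10}$. The dyon formula of Dijkgraaf, Verlinde and Verlinde predicts much more: $1/\chi_{10}$ should count stable objects of every rank, for every stability condition. We prove this for all primitive Chern characters and all Bridgeland stability conditions in the main component. The reduced Donaldson-Thomas invariant is a finite sum of Fourier coefficients of $1/\chi_{10}$, taken in a chamber which is read off from the central charge. The same formula holds for every divisible Chern character whose two Mukai vectors span a plane containing a vector of negative square. For the remaining divisible classes we prove it up to a constant independent of the stability condition.
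\end{abstract}

\maketitle

\section{Overview}

Throughout, $X$ is the product of a complex projective $K3$ surface $S$ with an elliptic curve $E$. Bryan \cite{Bryan} defined reduced Donaldson-Thomas invariants of $X$, which count curves up to translation, and computed the first cases of the Igusa cusp form conjecture of Oberdieck and Pandharipande \cite{OP}. That conjecture is now a theorem of Oberdieck, Pixton and Shen \cite{OPix,OS1}, and Oberdieck \cite{Ob} has extended it to imprimitive curve classes. The rank one theory of $X$ is therefore solved.

The physical prediction behind these results is not confined to curves. Dijkgraaf, Verlinde and Verlinde \cite{DVV} proposed that $1/\chi_{10}$ counts the quarter-BPS states of string theory on $X$. In geometric terms it should count stable objects of $D^b(X)$ of arbitrary rank. Such counts jump when the stability condition crosses a wall, and the Fourier coefficients of $1/\chi_{10}$ jump when the contour of integration crosses a pole. Sen \cite{Sen} and Cheng and Verlinde \cite{CV} proposed how to match the two. In this paper we give this prediction a precise form and prove it for every primitive Chern character and every stability condition in the main component (Theorem~\ref{thm:main}). In particular we obtain a closed formula for counts of stable sheaves of any positive rank (Corollary~\ref{cor:sheaves}).

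The closest earlier work is the following. Nesterov \cite{Nes} and Oberdieck \cite{Ob} related sheaves whose general $K3$ fiber is stable to the Gromov-Witten theory of moduli spaces of sheaves on $S$. In \cite[\S1.6]{Ob}, Oberdieck announced a reduction of these particular invariants to rank one by autoequivalences and wall-crossing; to our knowledge it has not appeared. For abelian threefolds, Oberdieck, Piyaratne and Toda \cite{OPT}, building on \cite{OS2}, showed that the action of an abelian variety kills almost all wall-crossing terms. We borrow that idea. Hotchkiss and Perry \cite{HP} combined it with deformation to move certain classes on abelian threefolds to rank one.

Our strategy is the following. To a class $v$ and a stability condition $\tau$ we attach a binary quadratic form $Y$, which is semidefinite whenever semistable objects exist. It plays the role of the imaginary part of the period matrix of $\chi_{10}$. We show that the walls where the invariant jumps are poles of $1/\chi_{10}$, and that the jumps equal the residues. The error in the formula is thus independent of $\tau$, and we are free to compute it at one convenient point. If the Mukai vectors of $v$ span a plane with a negative vector, there is a point where the moduli space is empty. Otherwise, for $v$ primitive, we find a point where it is a moduli space of sheaves. We then deform $S$ until an autoequivalence takes $v$ to rank one.

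\section{Definitions and conjectures}

Let $\Lambda=\ZZ\oplus\NS(S)\oplus\ZZ$ be the algebraic Mukai lattice, with the even pairing
\[
(r,\xi,s)\cdot(r',\xi',s')=\xi\cdot\xi'-rs'-r's .
\]
Let $\Gamma$ be the numerical Grothendieck group of $E$, with basis $e_1=[\O_E]$, $e_2=[\O_x]$. We write its Euler form as $\gamma\wedge\gamma'$, so that $e_1\wedge e_2=1$. Let $p_S,p_E$ be the projections of $X$. All functors are derived. The class of an object $F\in D^b(X)$ is
\[
v=\operatorname{ch}(F)\sqrt{\operatorname{td}X}=Q\otimes e_1+P\otimes e_2\in\Lambda\otimes\Gamma .
\]
Here $Q$ is the Mukai vector of the fiber $F_x=F|_{S\times\{x\}}$ and $P$ is that of $p_{S*}F$. The Euler form of $X$ is $\chi(u\otimes\gamma,u'\otimes\gamma')=-(u\cdot u')(\gamma\wedge\gamma')$.

We call $v$ \textbf{quarter-BPS} if $Q$ and $P$ are linearly independent. Any other non-zero class is \textbf{half-BPS}, and we always write it as $u\otimes\gamma$ with $\gamma$ primitive.

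Let $\Stab(S)$ be Bridgeland's distinguished component \cite{Br08}. Liu \cite{Liu} constructed stability conditions on $X$ from rational points of $\Stab(S)$. We show in Proposition~\ref{prop:stab} that they satisfy the support property on all of $\Lambda\otimes\Gamma$ and lie in a single connected component $\Stab(X)$ of the stability manifold, which we call the \textbf{main component}. We also show that for $\tau=(Z,\cP)\in\Stab(X)$, the semistable objects of class $v$ and fixed phase have a proper good moduli space $M_\tau(v)$.

The theory of Joyce and Song provides a constructible function
\[
f_\tau(v):M_\tau(v)\to\QQ
\]
which on the stable locus is the Behrend function $\nu$ \cite{Beh}; see \S\ref{sec:JS}. It is invariant under the abelian surface $A=E\times\operatorname{Pic}^0(E)$, which acts by translation and tensor product.

\begin{definition}
The \textbf{reduced} Donaldson-Thomas invariant is
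\[
\DT_\tau(v)=\int_{M_\tau(v)/A}f_\tau(v)\,de .
\]
The integral is taken over the orbits with respect to Euler characteristic, and each orbit is weighted by the reciprocal of the number of components of its stabilizer.
\end{definition}

This follows \cite{Bryan,OPT}. If $v$ is quarter-BPS, the stabilizers are finite (Lemma~\ref{lem:stabilizers}). If moreover $v$ is primitive and $\tau$ is generic, then $\DT_\tau(v)$ is the Behrend weighted Euler characteristic of the Deligne-Mumford stack $[M_\tau(v)/A]$.

We now describe the answer. Let $\sum c(4d-n^2)p^nq^d=2p+20+2p^{-1}+O(q)$ be the elliptic genus of $S$. The Igusa cusp form is
\[
\chi_{10}=q\tilde q\,\frac{(1-p)^2}{p}\prod_{\substack{d,h\geq0\\ (d,h)\neq(0,0)}}\ \prod_{n\in\ZZ}\left(1-p^nq^d\tilde q^{\,h}\right)^{c(4dh-n^2)} .
\]
Let $\Delta(q)=q\prod_{m\geq 1}(1-q^m)^{24}$. Define integers $C$ and $D$ by
\[
\frac1{\chi_{10}}=\sum C(m,n,l)\,q^mp^n\tilde q^{\,l},\qquad \frac1{\Delta}=\sum D(m)\,q^m,
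\]
where the coefficient of each $q^m\tilde q^{\,l}$ is expanded as a Laurent series in $p$.

The stability condition enters through a quadratic form. For $v=\sum u_i\otimes\gamma_i$ and $\gamma\in\Gamma_\RR$ put $v_\gamma=\sum(\gamma\wedge\gamma_i)u_i\in\Lambda_\RR$. If $Z(v)\neq0$, define
\[
Y(\gamma,\gamma')=-\Im\frac{Z(v_\gamma\otimes\gamma')}{Z(v)} .
\]
This bilinear form is symmetric, because $v_\gamma\otimes\gamma'-v_{\gamma'}\otimes\gamma=(\gamma\wedge\gamma')v$.

Suppose that $v$ is quarter-BPS and $Y$ is positive definite. There are finitely many sublattices $L\subset\Gamma$ with $v\in\Lambda\otimes L$. Call a basis $\gamma_1,\gamma_2$ of $L$ \emph{reduced} if the numbers $Y_{ij}=Y(\gamma_i,\gamma_j)$ satisfy $0\leq Y_{12}<\min(Y_{11},Y_{22})$. Writing $v=u_1\otimes\gamma_1+u_2\otimes\gamma_2$, we let $C_L(v,Y)$ be the average of
\[
C\left(u_1^2/2,\ u_1\cdot u_2,\ u_2^2/2\right)
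\]
over the reduced bases of $L$. Unless $L$ has an orthogonal basis, all the terms of this average are equal (\S\ref{sec:igusa}). Set
\[
\Ig_\tau(v)=(-1)^{Q\cdot P+1}\sum_{L\,:\ v\in\Lambda\otimes L}\frac{C_L(v,Y)}{[\Gamma:L]} .
\]
If $Y$ is not positive definite, set $\Ig_\tau(v)=0$.

\begin{conjecture}\label{conj}
For every quarter-BPS class $v$ and every $\tau\in\Stab(X)$ with $Z(v)\neq0$,
\[
\DT_\tau(v)=\Ig_\tau(v).
\]
\end{conjecture}

When $Q$ and $P$ span a primitive sublattice of $\Lambda$, only $L=\Gamma$ occurs, and this is the formula of \cite{DVV}. For Liu's stability conditions, $Y$ gives the contour of \cite{CV}; see \eqref{eq:Y}. Sums over sublattices were proposed in \cite{BSS,DGM,BCP} for the physical index, with different weights. Our weights extend those of \cite{Ob}. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $v=Q\otimes e_1+P\otimes e_2$ be a quarter-BPS class.
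\begin{enumerate}
\item The number $\Err(v)=\DT_\tau(v)-\Ig_\tau(v)$ is the same for all $\tau\in\Stab(X)$ with $Z(v)\neq0$.
\item If the span of $Q$ and $P$ contains a vector of negative square, then Conjecture~\ref{conj} holds for $v$.
\item If $v$ is primitive, then Conjecture~\ref{conj} holds for $v$.
\end{enumerate}
\end{theorem}

No genericity is assumed of $S$, $E$ or $\tau$. The half-BPS invariants reduce to known invariants of $S\times\CC$ (Proposition~\ref{prop:half}). So $\DT_\tau(v)$ is now determined for every primitive class.

To state the consequence for sheaves, let $Q=(r,\xi,s)$ be primitive with $r>0$ and let $P=(r',\xi',s')$. Let $H$ be an ample class on $S$ which is \emph{$Q$-generic}, that is, lies on no wall in the sense of \cite[\S4.C]{HL}. Let $\cN_H(v)$ be the moduli space of torsion-free sheaves of class $v$ on $X$ whose general fiber is Gieseker stable with respect to $H$. Put
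\[
\deg v=H\cdot(r'\xi-r\xi').
\]

\begin{corollary}\label{cor:sheaves}
If $\deg v>0$, then
\begin{equation}\label{eq:sheaves}
\int_{[\cN_H(v)/A]}\nu\,de=(-1)^{Q\cdot P+1}\sum_{k,u}\frac1k\,C\left(Q^2/2,\ -Q\cdot u,\ u^2/2\right),
\end{equation}
where the sum is over $k\geq1$ and $u\in\Lambda$ with $P+ku\in\ZZ Q$ and $0\leq\rk u<r$.
\end{corollary}

The rank one case is an input to our proof. The ideal sheaf of a curve of class $\beta+dE$ and holomorphic Euler characteristic $n$ has $Q=(1,0,1-d)$ and $P=(0,-\beta,-n)$, and then $[\cN_H(v)/A]=[\Hilb^{\beta+dE,n}(X)/E]$.

\begin{theorem}[\cite{OPix,OS1,Ob}]\label{thm:rank1}
If $\beta\neq 0$ is effective and $d\geq0$, then
\[
\int_{[\Hilb^{\beta+dE,n}(X)/E]}\nu\,de=(-1)^{n+1}\sum_{k|(\beta,n)}\frac1k\,C\left(d-1,\ n/k,\ \beta^2/2k^2\right).
\]
\end{theorem}

\section{Preliminaries and notation}

\subsection{The chambers of $1/\chi_{10}$}\label{sec:igusa}

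The following properties are well known.

\begin{lemma}\label{lem:igusa}
The coefficient $C(m,n,l)$ vanishes unless $m,l\geq-1$, and it is a symmetric function of the three integers $m$, $l$, $m+n+l$. Moreover
\[
C(m,n,l)-C(m,-n,l)=n\,D(m)D(l).
\]
\end{lemma}

\begin{proof}
The vanishing is clear. Put $p=x$, $q=xy$, $\tilde q=xz$. Since $c(k)=0$ for $k<-1$,
\[
\chi_{10}=xyz\prod_{(i,j,k)\in\ZZ_{\geq0}^3\setminus0}\left(1-x^iy^jz^k\right)^{c(2ij+2jk+2ki-i^2-j^2-k^2)},
\]
which is symmetric in $x,y,z$.

The coefficient of $q^m\tilde q^{\,l}$ in $1/\chi_{10}$ is $p(1-p)^{-2}g(p)$, where $g$ is a Laurent polynomial with $g(p)=g(p^{-1})$. The elliptic genus equals $24$ at $p=1$, so $g(1)=D(m)D(l)$. This coefficient therefore differs from $D(m)D(l)\sum_{n\geq1}np^n$ by a symmetric Laurent polynomial.
\end{proof}

Recall the reduction theory of a positive definite lattice $L$ of rank two. If $L$ has an orthogonal basis, that basis is the only reduced one up to signs and order. Otherwise the triple $(\gamma_1,-\gamma_2,\gamma_2-\gamma_1)$ attached to a reduced basis is unique up to order and an overall sign. A change of reduced basis then permutes $u_1^2$, $u_2^2$, $(u_1+u_2)^2$, so by the lemma it does not change the coefficient.

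Let $Y_0$ be positive definite and let $Y$ be close to $Y_0$. It follows that $C_L(v,Y)=C_L(v,Y_0)$ unless $L$ has a $Y_0$-orthogonal basis $\gamma_1,\gamma_2$, in which case
\begin{equation}\label{eq:residue}
C_L(v,Y)-C_L(v,Y_0)=\tfrac12\sgn(Y_{12})\,(u_1\cdot u_2)\,D(u_1^2/2)\,D(u_2^2/2).
\end{equation}

\subsection{Restricting stability conditions to $S$}

In this subsection $\tau=(Z,\cP)$ is any numerical, locally finite stability condition on $X$; the support property is not needed. By \cite[Theorem~3.5.1]{Pol}, $\tau$ is fixed by the connected group $A$. For a stable sheaf $V$ on $E$ of class $\gamma$, put
\[
F_V=p_{S*}(F\otimes p_E^*V^\vee).
\]
If $F$ has class $v$, then $F_V$ has Mukai vector $v_\gamma$. Note that $F_{\O_x}=F_x[-1]$. The next lemma is a variant of the restriction and uniqueness results of \cite{LMPSZ}.

\begin{lemma}\label{lem:restrict}
\begin{enumerate}
\item The categories $\cP_V(\phi)=\{G:G\boxtimes V\in\cP(\phi)\}$ and the central charge $Z(-\otimes\gamma)$ form a stability condition $\tau_V$ on $S$, which depends only on $\gamma$.
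\item If $F\in\cP(\phi)$, then $F_V\in\cP_V[\phi-1,\phi]$. If $F$ is stable and not of the form $G\boxtimes V$, then $F_V\in\cP_V(\phi-1,\phi)$.
\item $\tau$ is determined by $Z$ and $\tau_{\O_x}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Applying an autoequivalence of $D^b(E)$, we may take $V=\O_x$. Let $i$ be the inclusion of $S\times\{x\}$. An object fixed by $\operatorname{Pic}^0(E)$ is supported on finitely many fibers, since a sheaf on $E$ fixed by this group has rank zero. The Harder-Narasimhan (HN) factors of $i_*G$ are fixed. So are their stable factors, because a divisible group acts trivially on a finite set. Objects on different fibers are orthogonal, so all these factors are supported on $S\times\{x\}$.

A stable object $F$ with this support is a pushforward. Indeed, a local coordinate $z$ at $x$ lets us view $F$ as an object on $S\times\mathbb A^1$. The resolution of the diagonal of $\mathbb A^1$ presents it as the cone of $z-T$ on $p_S^*p_{S*}F$, where $T$ is induced by the action of $z$ on $F$. Since $z$ is nilpotent in $\operatorname{End}(F)=\CC$, we have $T=0$ and $F\cong i_*p_{S*}F$.

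Hence $p_{S*}$ takes the HN filtration of $i_*G$ to a filtration of $G$ with factors in the categories $\cP_V(\phi)$. The required vanishing of morphisms holds because $i_*$ is faithful. Finally, $A$ acts transitively on the stable sheaves of class $\gamma$.

(2) Adjunction and Serre duality give
\[
\Hom(G\boxtimes V,F)=\Hom(G,F_V),\qquad\Hom(F,G\boxtimes V)=\Hom(F_V[1],G).
\]
This bounds the phases of $F_V$. If a bound is attained, there is a non-zero map between $F$ and a stable object $G\boxtimes V$ of phase $\phi$.

(3) Let $\tau'=(Z,\cP')$ have the same restriction. Take $F\in\cP(\phi)$ and $F'\in\cP'(\phi')$ with $\phi>\phi'+1$. By (2), $\Ext^{\leq0}(F_x,F'_x)=0$ for all $x$, so $\Hom(F,F')=0$ by base change. The same holds with $\tau$ and $\tau'$ exchanged. Thus $\cP'(\phi)\subset\cP[\phi-1,\phi+1]$, and since the central charges agree, $\tau=\tau'$ by \cite[Lemma~2.15]{LMPSZ}.
\end{proof}

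The stabilizer in $A$ of a stable sheaf of class $\gamma$ on $E$ is an elliptic curve $B_\gamma$. For independent primitive classes,
\begin{equation}\label{eq:B}
|B_{\gamma_1}\cap B_{\gamma_2}|=(\gamma_1\wedge\gamma_2)^2 .
\end{equation}

\begin{lemma}\label{lem:stabilizers}
Let $F\in\cP(\phi)$ have class $v\neq0$. Then $Y$ is positive semidefinite. If $v=u\otimes\gamma$ is half-BPS, every stable factor of $F$ has the form $G\boxtimes V$ with $V$ of class $\pm\gamma$. If $v$ is quarter-BPS, the stabilizer of $F$ in $A$ is finite.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:restrict}(2), $\Im\big(e^{-i\pi\phi}Z(F_V\boxtimes V)\big)\leq0$. Hence $Y(\gamma,\gamma)\geq0$ for all primitive $\gamma$, and so for all $\gamma$.

If $v=u\otimes\gamma$ and $V$ has class $\pm\gamma$, equality holds for $F$ and therefore for each stable factor $F'$. Unless $F'$ has the stated form, Lemma~\ref{lem:restrict}(2) gives $F'_V=0$ for all such $V$, which forces $F'=0$.

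Suppose a connected subgroup $B\neq0$ of $A$ fixes $F$. For each $G\in D^b(S)$, it fixes the stable factors of $p_{E*}(F\otimes p_S^*G)$. Hence $B=B_\gamma$ for some $\gamma$, and all these objects have classes in $\ZZ\gamma$. So $v\in\Lambda\otimes\gamma$.
\end{proof}

\section{Constructing the main component}

Let $\sigma=(Z_\sigma,\cA)\in\Stab(S)$ be \emph{rational}, meaning that $Z_\sigma$ takes values in $\QQ(i)$. Abramovich and Polishchuk \cite{AP} construct a Noetherian heart $\cA_E\subset D^b(X)$ which contains the pushforward of $\cA$ from each fiber. An object $K\in D^b(X)$ is \emph{flat} if $K_x\in\cA$ for all $x$. The flat objects are exactly the objects of $\cA_E$ having no non-zero subobject supported on finitely many fibers.

For a class $Q\otimes e_1+P\otimes e_2$ and a rational number $t>0$, write
\[
Z_\sigma(Q)=a+ic,\qquad Z_\sigma(P)=b+id,\qquad\kappa=\frac ac,\qquad\mu_t=\frac{d-ta}{c}.
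\]
The slopes $-\kappa$ and $\mu_t$ are $+\infty$ when $c=0$. We use the following results of Liu \cite[\S\S3--4]{Liu}. The inequality in (L2) is a form of the positivity lemma of Bayer and Macr\`i.
\begin{itemize}
\item[(L1)] On $\cA_E$ we have $c\geq0$, and $c=0$ implies $d\geq0\geq a$. Both slopes $-\kappa$ and $\mu_t$ have HN filtrations.
\item[(L2)] An object with $c>0$ is $(-\kappa)$-semistable if and only if it is flat with $\sigma$-semistable general fiber. Such an object satisfies $bc\geq ad$.
\item[(L3)] Tilt $\cA_E$ at $\mu_t=0$, shifting the part of slope $\leq0$. With the central charge
\[
Z=Z_\sigma(P)-itZ_\sigma(Q)=(b+tc)+i(d-ta),
\]
this gives a locally finite stability condition on $X$.
\end{itemize}
We denote it by $\sigma\boxtimes t$. By construction $(\sigma\boxtimes t)_{\O_x}=\sigma$. With $\zeta=Z_\sigma(P)/Z_\sigma(Q)$ and $\gamma=me_1+ne_2$, a direct computation gives
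\begin{equation}\label{eq:Y}
|\zeta-it|^2\,Y(\gamma,\gamma)=t\,|n-\zeta m|^2-(\Im\zeta)\,|n-itm|^2 .
\end{equation}

Let $\mathcal G$ be the group of autoequivalences of $D^b(X)$ generated by the shift, twists by line bundles, the spherical twist $T_{\O_S}$ in the first factor, and a Fourier-Mukai transform $\Psi$ in the second with $\Psi(\O_E)=\O_0$ and $\Psi(e_2)=-e_1$. The autoequivalences of $D^b(S)$ used here preserve $\Stab(S)$ \cite{Br08,Har}. Those of $D^b(E)$ induce all of $\mathrm{SL}(\Gamma)$.

\begin{proposition}\label{prop:stab}
The stability conditions $\sigma\boxtimes t$ satisfy the support property on $\Lambda\otimes\Gamma$ and lie in one connected component $\Stab(X)$, which is preserved by $\mathcal G$. For $\tau\in\Stab(X)$, the semistable objects of a given class and phase form an open substack, of finite type, of the stack of complexes, and it has a proper good moduli space.
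\end{proposition}

The proof uses the following form of Liu's quadratic inequality, which we will need again in Section~\ref{sec:sheaves}.

\begin{lemma}\label{lem:abel}
Let $0=K_0\subset\dots\subset K_n=K$ be a filtration in $\cA_E$ whose factors have invariants $a_j,b_j,c_j,d_j,\kappa_j,\mu_j$ with $c_j>0$ and $b_jc_j\geq a_jd_j$. Assume one of the following.
\begin{enumerate}
\item The $\kappa_j$ are increasing, and $\mu_t(K_j)\leq\mu_t(K)$ for all $j\geq 1$.
\item The $\mu_j$ are non-increasing, and $\kappa(K_j)\geq\kappa(K)$ for all $j\geq 1$.
\end{enumerate}
Then the invariants of $K$ satisfy
\[
b-\kappa d\geq t\sum_j c_j(\kappa_j-\kappa)^2 .
\]
\end{lemma}

\begin{proof}
Since $d_j=c_j(\mu_j+t\kappa_j)$ and $\sum c_j(\kappa_j-\kappa)=0$,
\[
b-\kappa d\geq\sum(\kappa_j-\kappa)d_j=\sum c_j(\kappa_j-\kappa)(\mu_j-\mu_t(K))+t\sum c_j(\kappa_j-\kappa)^2 .
\]
In case (1), the partial sums of $c_j(\mu_j-\mu_t(K))$ are $\leq0$ and the total is $0$. In case (2), the partial sums of $c_j(\kappa_j-\kappa)$ are $\geq0$ and the total is $0$. In either case, summation by parts shows that the first sum on the right is non-negative.
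\end{proof}

Case (1) applies to the $(-\kappa)$-HN filtration of any $\mu_t$-semistable object with $c>0$. In particular such an object satisfies $bc\geq ad$.

\begin{proof}[Proof of Proposition~\ref{prop:stab}]
\emph{The support property.} Fix a norm on $\Lambda_\RR$ and a constant $C_\sigma$ with $\|u\|\leq C_\sigma|Z_\sigma(u)|$ for all classes of $\sigma$-semistable objects. It can be chosen locally bounded in $\sigma$. Let $F$ be stable for $\tau=\sigma\boxtimes t$.

By Lemma~\ref{lem:restrict}(3), the construction $\sigma\mapsto\sigma\boxtimes t$ commutes with rescaling the central charge by $\QQ(i)^*$. So we may assume that $F$ has phase $1$. Then either $F\in\cA_E$ and $a=c=0$, so that $Q=0$, or $F=K[1]$ with $K$ $\mu_t$-semistable of slope $0$. In the second case, let $Q_j$ be the Mukai vectors of the fibers of the $(-\kappa)$-HN factors of $K$. Since $d=ta$, Lemma~\ref{lem:abel} gives
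\begin{equation}\label{eq:support}
|Z(F)|\geq b+tc\geq t\sum c_j(1+\kappa_j^2)\geq t\sum|Z_\sigma(Q_j)|\geq t\,\|Q\|/C_\sigma .
\end{equation}

By Lemma~\ref{lem:restrict}(2), if $G\boxtimes\O_E\in\cP(\phi)$ then $G$ has $\sigma$-phases in $[\phi,\phi+1]$. So $\tau_{\O_E}$ is within distance $1/2$ of the rescaling $\sigma'$ of $\sigma$ by $-it=te^{-i\pi/2}$. They have the same central charge, so they are equal \cite[Lemma~6.4]{Br07}. Lemma~\ref{lem:restrict}(3) now gives $\Psi(\tau)=\sigma'\boxtimes t^{-1}$. Applying \eqref{eq:support} to $\Psi(F)$ we get $\|P\|\leq C_\sigma|Z(F)|$. This proves the support property, with a constant locally bounded in $(\sigma,t)$.

\emph{Connectedness.} Let $(\sigma,t)$ and $(\sigma',t')$ be rational points close to a given point of $\Stab(S)\times\RR_{>0}$. By the uniform support property and \cite[Theorem~7.1]{Br07}, $\sigma\boxtimes t$ has a small deformation $\tau'$ with the central charge of $\sigma'\boxtimes t'$. The restriction $\tau'_{\O_x}$ is close to $\sigma$ and has central charge $Z_{\sigma'}$, so it equals $\sigma'$. Hence $\tau'=\sigma'\boxtimes t'$. As rational points are dense, all the $\sigma\boxtimes t$ lie in one component.

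\emph{Invariance.} We have treated $\Psi$. If $\Phi$ is an autoequivalence of $D^b(S)$ preserving $\Stab(S)$, then $\Phi(\sigma\boxtimes t)=\Phi(\sigma)\boxtimes t$ by Lemma~\ref{lem:restrict}(3). It remains to treat $\otimes\,\O_E(x)$. By \eqref{eq:support}, semistable objects satisfy $|Z_\sigma(Q)|\leq|Z|/t$. For $t$ large we can therefore deform $\sigma\boxtimes t$ along the central charges $Z-\theta Z_\sigma(Q)$, $0\leq\theta\leq1$. The restriction to the fibers stays constant, so the endpoint is $(\sigma\boxtimes t)\otimes\O_E(x)$.

\emph{Moduli.} Let $m$ denote mass. Halpern-Leistner and Robotis \cite{HLR} prove the stated properties of the moduli stacks for any stability condition with a mass-Hom bound: for every object $G$, the ratio $\dim\Hom(G,F)/m(F)$ is bounded. It suffices to bound $\dim\Hom^*(G,F)$ for the generators $G=\mathcal L\boxtimes V$, where $\mathcal L$ is a line bundle and $V$ is $\O_E$ or $\O_x$.

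Mass is subadditive in triangles \cite{Ike}, and the masses at two points of one component have bounded ratio \cite[\S8]{Br07}. The spherical twists $T_V$ and $T_{\mathcal L}$ preserve $\Stab(X)$ and $\Stab(S)$ respectively, and $\tau_V\in\Stab(S)$ by continuity. The triangles
\[
F_V\boxtimes V\to F\to T_VF,\qquad\Hom^*(\mathcal L,F_V)\otimes\mathcal L\to F_V\to T_{\mathcal L}F_V
\]
therefore give constants $C',C''$ with $\dim\Hom^*(\mathcal L\boxtimes V,F)\leq C'm_{\tau_V}(F_V)\leq C''m_\tau(F)$.
\end{proof}

The group $\mathcal G$ normalizes $A$ and acts on classes through $\mathrm O(\Lambda)\times\mathrm{SL}(\Gamma)$, preserving the parity of $Q\cdot P$. Hence $\DT_\tau(v)$ and $\Ig_\tau(v)$ are both unchanged when $\mathcal G$ acts on the pair $(\tau,v)$.

\section{Computing the jumps of $\DT_\tau(v)$}

\subsection{The Joyce-Song formula}\label{sec:JS}

Let $\epsilon_\tau(v)$ be the class $v$ part of the logarithm, in the motivic Hall algebra, of the stack of semistable objects of a given phase. The value of $f_\tau(v)$ at a point of $M_\tau(v)$ is the generalized Donaldson-Thomas invariant of the part of $\epsilon_\tau(v)$ lying over that point \cite[\S\S5.3, 6.2]{JS}. The integration map of Joyce and Song is a morphism of Lie algebras \cite[Theorem~5.14]{JS}. This rests on two identities for the Behrend function, which hold for complexes on $X$ by \cite{Toda20,Bu}; compare \cite[\S\S2, 4]{OPT}.

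Fix $\tau_0=(Z_0,\cP_0)$, a class $v$ of $\tau_0$-phase $\phi$, and a nearby $\tau=(Z,\cP)$. By the support property, only finitely many classes $w$ occur in $\cP_0(\phi)$ as subquotients of objects of class $v$. For these classes, $\tau$-semistability means membership in $\cP_0(\phi)$ together with semistability for the phase $\phi_Z$ of $Z$ within that abelian category. Let $g(w)$ be the pushforward of $f_\tau(w)$ to $M_{\tau_0}(w)$. The HN identity in the Hall algebra and the Baker-Campbell-Hausdorff formula give
\begin{equation}\label{eq:JS}
f_{\tau_0}(v)=g(v)+\frac12\sum_{\substack{w_1+w_2=v\\ \phi_Z(w_1)>\phi_Z(w_2)}}\{g(w_1),g(w_2)\}+\cdots .
\end{equation}
The omitted terms are finitely many iterated brackets of three or more functions $g(w_i)$, and
\[
\{g_1,g_2\}=(-1)^{\chi(w_1,w_2)+1}\chi(w_1,w_2)\cdot\oplus_*(g_1\boxtimes g_2),
\]
where $\oplus$ is the direct sum map. The identity \eqref{eq:JS} holds pointwise. To check it at a polystable object, apply the Joyce-Song morphism in the Serre subcategory generated by its stable summands, graded by their multiplicities.

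All the maps involved are $A$-equivariant. By Lemma~\ref{lem:stabilizers}, the identity component of the stabilizer of a point of $M_\tau(w)$ or $M_{\tau_0}(w)$ is $B_\gamma$ if $w=u\otimes\gamma$, and is trivial if $w$ is quarter-BPS. Therefore the integral of $g(w)$ over $M_{\tau_0}(w)/A$ is $\DT_\tau(w)$.

\subsection{Half-BPS classes}

For $0\neq u\in\Lambda$ put
\[
J(u)=\sum_{k|u}\frac1{k^2}\,D\left(u^2/2k^2\right).
\]
All terms are non-negative, and $J(u)>0$ if $u^2\geq-2$.

\begin{proposition}\label{prop:half}
For every $\tau\in\Stab(X)$ we have $\DT_\tau(u\otimes\gamma)=-J(u)$. There is a constant $\varepsilon_\tau>0$ such that, whenever $J(u)\neq0$,
\begin{equation}\label{eq:nondeg}
|Z(u\otimes\gamma)|\geq\varepsilon_\tau\|u\|\,\|\gamma\|\qquad\text{for all }\gamma\in\Gamma_\RR .
\end{equation}
For such $u$, the number $\Im\big(Z(u\otimes\gamma')/Z(u\otimes\gamma)\big)$ has the sign of $\gamma\wedge\gamma'$.
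\end{proposition}

\begin{proof}
Let $v=u\otimes\gamma$. By Lemma~\ref{lem:stabilizers}, all classes in \eqref{eq:JS} lie in $\Lambda\otimes\gamma$, where $\chi$ vanishes. So $\DT_\tau(v)$ is constant on the locus $Z(v)\neq0$, which is connected, being the complement of a complex hypersurface.

Using $\mathcal G$, assume that $\gamma=e_2$ and that $u$ has positive rank and positive degree for a generic polarization of $S$. Take $\tau=\sigma\boxtimes t$, where $\sigma$ is chosen so that the $\sigma$-semistable objects of class $u$ are the Gieseker semistable sheaves \cite[\S14]{Br08}, \cite[\S6]{Toda08}. By Lemma~\ref{lem:stabilizers} and the proof of Lemma~\ref{lem:restrict}(1), $F$ is $\tau$-semistable of class $v$ exactly when it is supported on finitely many fibers and $p_{S*}F$ is $\sigma$-semistable. These objects are the Gieseker semistable sheaves of class $v$.

Sheaves on different fibers are orthogonal, so $f_\tau(v)$ vanishes at sheaves supported on more than one fiber. Thus $\DT_\tau(v)$ is the contribution of the sheaves supported on $S\times\{0\}$. For the same reason, and because $e(\CC)=1$, this contribution is the Joyce-Song invariant of $S\times\CC$ in class $u$. That invariant equals $-J(u)$ by the multiple cover formula of Toda, Maulik and Thomas \cite[Corollary~6.10]{MT}.

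If $J(u)\neq0$, semistable objects of class $u\otimes\gamma$ thus exist wherever $Z(u\otimes\gamma)\neq0$. The support property holds locally uniformly, so $Z(u\otimes\gamma)$ never vanishes, and \eqref{eq:nondeg} holds for primitive $\gamma$. It extends to $\Gamma_\RR$ by homogeneity and density. The orientation of the isomorphism $Z(u\otimes-):\Gamma_\RR\to\CC$ is then constant on $\Stab(X)$. At $\sigma\boxtimes t$ we have $Z(u\otimes e_2)/Z(u\otimes e_1)=i/t$.
\end{proof}

\subsection{Quarter-BPS classes}

Let $v$ be quarter-BPS. A \emph{splitting} of $v$ is an unordered pair of half-BPS classes $w_i=u_i\otimes\gamma_i$ with $w_1+w_2=v$ and $J(u_1)J(u_2)\neq0$. Put $\delta=\gamma_1\wedge\gamma_2$, which is non-zero. The splitting is \emph{aligned} at $\tau$ if $Z(w_1)/Z(w_2)\in\RR_{>0}$.

\begin{lemma}\label{lem:aligned}
Suppose $Z(v)\neq 0$. A splitting is aligned if and only if $Y$ is positive definite and $Y(\gamma_1,\gamma_2)=0$.
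\end{lemma}

\begin{proof}
Let $\lambda_i=Z(w_i)/Z(v)$, so that $\lambda_1+\lambda_2=1$. We have $v_{\gamma_1}=\delta u_2$ and $v_{\gamma_2}=-\delta u_1$. Hence
\begin{equation}\label{eq:Y12}
Y_{12}=-\delta\,\Im\lambda_2 .
\end{equation}
When this vanishes, the $\lambda_i$ are real and
\[
Y_{11}=-\delta\lambda_2\Im\frac{Z(u_2\otimes\gamma_1)}{Z(u_2\otimes\gamma_2)},\qquad
Y_{22}=\delta\lambda_1\Im\frac{Z(u_1\otimes\gamma_2)}{Z(u_1\otimes\gamma_1)} .
\]
By Proposition~\ref{prop:half}, these have the signs of $\lambda_2$ and $\lambda_1$ respectively.
\end{proof}

\begin{proposition}\label{prop:jump}
If $Z_0(v)\neq0$ and $\tau$ is close to $\tau_0$, then
\[
\DT_\tau(v)-\DT_{\tau_0}(v)=\frac{(-1)^{Q\cdot P+1}}2\sum\sgn(Y_{12})\,\frac{u_1\cdot u_2}{|\delta|}\,J(u_1)J(u_2),
\]
where the sum is over the splittings aligned at $\tau_0$, and $Y$ is computed at $\tau$.
\end{proposition}

\begin{proof}
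Integrate \eqref{eq:JS} over $M_{\tau_0}(v)/A$. A bracket of $n$ functions contributes a multiple of the integral of $g(w_1)\boxtimes\dots\boxtimes g(w_n)$ over $\big(\prod M_{\tau_0}(w_i)\big)/A$. The integrand is invariant under $A^n$. Each half-BPS factor contributes $1$ to the dimension of an $A^n$-orbit, and each quarter-BPS factor contributes $2$. If the total exceeds $2$, the quotient of the orbit by $A$ is an abelian variety of positive dimension, and the integral vanishes.

This leaves $n=2$ with both classes half-BPS. By \eqref{eq:B}, the map $A\to A/B_{\gamma_1}\times A/B_{\gamma_2}$ is an isogeny of degree $\delta^2$, and its kernel acts trivially. The integral is therefore
\[
\delta^{-2}\,\DT_\tau(w_1)\DT_\tau(w_2)=\delta^{-2}J(u_1)J(u_2).
\]
Finally, $\chi(w_1,w_2)=-\delta\,u_1\cdot u_2\equiv Q\cdot P\pmod2$, and by \eqref{eq:Y12} the inequality $\phi_Z(w_1)>\phi_Z(w_2)$ means $\sgn Y_{12}=\sgn\delta$.
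\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(1) and (2)}

The locus $Z(v)\neq0$ is connected, so for (1) it suffices to show that $\DT_\tau(v)-\Ig_\tau(v)$ is constant near each of its points $\tau_0$. Let $Y_0$ be the form at $\tau_0$.

Suppose first that $Y_0$ is positive definite. Write a $Y_0$-orthogonal basis of a lattice $L$ as $k_1\gamma_1,k_2\gamma_2$, with $\gamma_i$ primitive and $k_i\geq 1$. Then $v\in\Lambda\otimes L$ means that $v=u_1\otimes\gamma_1+u_2\otimes\gamma_2$ with $u_i\in k_i\Lambda$, and $[\Gamma:L]=k_1k_2|\delta|$. If \eqref{eq:residue} is non-zero for $L$, this decomposition is a splitting. So by Lemma~\ref{lem:aligned}, the lattices which contribute are indexed by an aligned splitting together with divisors $k_i|u_i$. A given splitting contributes
\[
\frac{(-1)^{Q\cdot P+1}}2\sgn(Y_{12})\sum_{k_1|u_1,\ k_2|u_2}\frac1{k_1k_2|\delta|}\cdot\frac{u_1\cdot u_2}{k_1k_2}\,D\Big(\frac{u_1^2}{2k_1^2}\Big)D\Big(\frac{u_2^2}{2k_2^2}\Big)
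\]
to $\Ig_\tau(v)-\Ig_{\tau_0}(v)$. This is exactly its term in Proposition~\ref{prop:jump}.

Suppose now that $Y_0$ is not positive definite. No splitting is aligned, so $\DT_\tau(v)$ is constant near $\tau_0$. We claim that $\Ig_\tau(v)=0$ near $\tau_0$. If not, there are a lattice $L$ and a sequence $\tau_k\to\tau_0$ with $Y_k$ positive definite and $C_L(v,Y_k)\neq0$. Then $Y_0$ is semidefinite and degenerate.

Let $\gamma^{(k)}$ be a $Y_k$-shortest non-zero vector of $L$. Since $\det Y_k\to0$, we have $Y_k(\gamma^{(k)},\gamma^{(k)})\to0$. After passing to a subsequence, $\gamma^{(k)}/\|\gamma^{(k)}\|$ converges to a vector $\gamma_0$ in the kernel of $Y_0$. This says that
\begin{equation}\label{eq:kernel}
Z_0(v_{\gamma_0}\otimes\Gamma_\RR)\subset\RR\,Z_0(v).
\end{equation}
On the other hand, $\gamma^{(k)}$ is the first vector of a reduced basis. In that basis $v_{\gamma^{(k)}}$ is a multiple of $u_2$, and $u_2^2\geq-2$ by Lemma~\ref{lem:igusa}. So \eqref{eq:nondeg} holds at $\tau_0$ for $u=v_{\gamma^{(k)}}$, and in the limit for $u=v_{\gamma_0}$, which is non-zero. Thus $Z_0(v_{\gamma_0}\otimes-)$ is injective, contradicting \eqref{eq:kernel}. This proves (1).

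\begin{lemma}\label{lem:empty}
If $\Im\big(Z_\sigma(P)\overline{Z_\sigma(Q)}\big)>0$ for some $\sigma\in\Stab(S)$, then $\Err(v)=0$.
\end{lemma}

\begin{proof}
We may take $\sigma$ rational. For $t<\Im\zeta$, equation \eqref{eq:Y} gives $Y(e_2,e_2)<0$ at $\tau=\sigma\boxtimes t$. So $\Ig_\tau(v)=0$, and $M_\tau(v)$ is empty by Lemma~\ref{lem:stabilizers}.
\end{proof}

Consider the open set of vectors in $\Lambda_\CC$ whose real and imaginary parts span a positive plane. The central charges of points of $\Stab(S)$ are dense in one of its two components \cite{Br08}. The lattice $\Lambda$ has signature $(2,\rk\NS(S))$. So if the span of $Q$ and $P$ contains a negative vector, that component contains a central charge vanishing on this vector. Its values on $Q$ and $P$ are linearly dependent over $\RR$, and a small perturbation satisfies the hypothesis of Lemma~\ref{lem:empty}. This proves (2).\qed

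\section{The case of sheaves}\label{sec:sheaves}

We return to the setting of Corollary~\ref{cor:sheaves}: $Q=(r,\xi,s)$ is primitive, $r>0$, and $H$ is $Q$-generic. We also write $H$ for its pullback to $X$, and $[S]$ for the class of a fiber. A sheaf of class $v$ has $(c_1^2-2r\operatorname{ch}_2)\cdot H=2\deg v$. We will use Langer's form of the Bogomolov inequality \cite[Theorem~3.2]{Lan}: if $H'$ is nef with $H'\cdot H$ numerically non-zero, and a torsion-free sheaf is semistable for the slope $c_1\cdot H'\cdot H/\rk$, then $\deg\geq0$. With $H'=[S]$, this applies whenever the general fiber is slope semistable.

\begin{proposition}\label{prop:sheaves}
If $\deg v<0$, then $\Err(v)=0$. If $\deg v>0$, there is a $\tau\in\Stab(X)$ for which all semistable objects of class $v$ are stable, $M_\tau(v)=\cN_H(v)$, and $\Ig_\tau(v)$ is the right side of \eqref{eq:sheaves}.
\end{proposition}

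\begin{proof}
Choose an integer $\lambda$ with
\begin{equation}\label{eq:lambda}
H\cdot\xi+\lambda H^2r>|\deg v| .
\end{equation}
Let $\sigma$ be Bridgeland's stability condition with $Z_\sigma(u)=e^{(-\lambda+i\rho)H}\cdot u$, where $\rho$ is a large integer. Its heart $\cA$ consists of the complexes $G$ in degrees $-1,0$ such that $\mathcal H^{-1}(G)$ is torsion-free with HN slopes $\leq-\lambda H^2$, and $\mathcal H^0(G)$ has no torsion-free quotient of slope $\leq-\lambda H^2$. For $\rho$ large, the $\sigma$-semistable objects of class $Q$ in $\cA$ are the Gieseker stable sheaves, and they are $\sigma$-stable \cite[\S14]{Br08}, \cite[\S6]{Toda08}.

The invariants of $v$ satisfy
\[
c=\rho(H\cdot\xi+\lambda H^2r)>0,\qquad bc-ad=\tfrac12\rho^3H^2\deg v+O(\rho).
\]
Fix $\rho$ so large that $bc-ad$ has the sign of $\deg v$. If $\deg v<0$, Lemma~\ref{lem:empty} applies. From now on $\deg v>0$.

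\smallskip
\emph{Step 1: $\cN_H(v)$ consists of the flat objects of class $v$ with $\sigma$-semistable general fiber.}

If $G$ is a non-zero torsion-free sheaf on $S$ of slope $\leq-\lambda H^2$, with Mukai vector $u$, then by \eqref{eq:lambda}
\begin{equation}\label{eq:neg}
\deg(v-u\otimes e_2)\leq\deg v-(\rk G)(H\cdot\xi+\lambda H^2r)<0 .
\end{equation}
Let $F\in\cN_H(v)$. Each $F_x$ is a sheaf. If $F_x\notin\cA$, it has a quotient $G$ as above, and the kernel of $F\to F_x\to G$ violates the Bogomolov inequality. So $F$ is flat.

Conversely, let $K$ be flat with $\sigma$-semistable general fiber. For $j\neq0$, the sheaf $\mathcal H^j(K)$ is supported on finitely many fibers. If it is non-zero over $x$, then $K_x$ has cohomology in both degrees $j-1$ and $j$, which is impossible. So $K$ is a sheaf.

Its torsion subsheaf $T$ is supported on finitely many fibers. Near such a fiber, the kernels of the powers of a local coordinate filter $T$ by subsheaves of $\mathcal H^{-1}(K_x)$. If $T\neq0$, then \eqref{eq:neg} applies to $G=p_{S*}T$, and $K/T$ violates the Bogomolov inequality. So $K\in\cN_H(v)$.

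\smallskip
\emph{Step 2: for large $t$, $\cN_H(v)$ consists of the $\mu_t$-semistable objects of class $v$, and none of them is an extension of two non-zero $\mu_t$-semistable objects of the same slope.}

Since $Z_\sigma(\Lambda)$ is discrete, there is an $\varepsilon>0$, independent of $t$, such that the sum $\sum c_j(\kappa_j-\kappa)^2$ in Lemma~\ref{lem:abel} is at least $\varepsilon$ unless every $\kappa_j$ equals $\kappa$. Take $t>(b-\kappa d)/\varepsilon$.

If $K$ is $\mu_t$-semistable, case (1) of the lemma shows that its $(-\kappa)$-HN filtration is trivial. By (L2) and Step 1, $K\in\cN_H(v)$.

Conversely let $K\in\cN_H(v)$. It has no non-zero subobject with $c=0$. Since its general fiber is stable, each subobject $K'$ with $0<c(K')<c$ has $\kappa(K')>\kappa$. Case (2) of the lemma now rules out any filtration with two or more $\mu_t$-semistable factors of non-increasing slope. This gives both remaining assertions.

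\smallskip
\emph{Step 3: the choice of $\tau$.}

Let $\theta=\mu_t(v)/t$ and $\sigma'=(Z_\sigma+\theta\Im Z_\sigma,\cA)$. Replacing $\sigma$ by $\sigma'$ leaves $\cA_E$, $c$, $d$ and $b-\kappa d$ unchanged. It shifts $\mu_t$ by a constant, so that now $\mu_t(v)=0$. Let $\tau_0=\sigma'\boxtimes t$. Then $Z_0(v)>0$. The category $\cP_0(0)$ consists of the objects $F$ whose only cohomology objects with respect to $\cA_E$ are
\begin{itemize}
\item $H^0(F)$, which is zero or $\mu_t$-semistable of slope $0$;
\item $H^1(F)$, which has $a=c=d=0$.
\end{itemize}
Let $\tau$ be the deformation of $\tau_0$ with central charge $w\mapsto Z_0(w)+i\eta\,c(w)$, for small $\eta>0$. The class $v$ acquires a positive phase, while the objects $H^1(F)[-1]$ keep phase $0$.

If $F$ is $\tau$-semistable of class $v$, its quotient $H^1(F)[-1]$ must therefore vanish. So $F\in\cN_H(v)$ by Step 2.

Conversely let $K\in\cN_H(v)$, and let $0\to F'\to K\to F''\to0$ be exact in $\cP_0(0)$ with $F',F''\neq0$. Then $H^1(F'')=0$, so $H^0(F'')\neq0$, and we have an exact sequence
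\[
0\to H^0(F')\to K\to H^0(F'')\to H^1(F')\to0 .
\]
The image of $K$ in $H^0(F'')$ has the same invariants $a,c,d$ as $H^0(F'')$, so it is non-zero and semistable of slope $0$. By Step 2, $H^0(F')=0$. Thus $F'$ has smaller phase than $K$, and $K$ is $\tau$-stable.

\smallskip
\emph{Step 4: the chamber.}

Since $Q$ is primitive, a lattice $L$ with $v\in\Lambda\otimes L$ has a basis $\gamma_1=e_1+je_2$, $\gamma_2=ke_2$, where $k=[\Gamma:L]$ and $j$ is determined modulo $k$. In this basis
\[
v=Q\otimes\gamma_1-u\otimes\gamma_2,\qquad P+ku=jQ .
\]
We normalize $j$ by $0\leq jr-r'<kr$, that is, by $0\leq\rk u<r$. The lattices $L$ then correspond to the pairs $(k,u)$ in \eqref{eq:sheaves}. It remains to show that these bases are reduced, with $Y_{12}>0$. This is an open condition, so we check it at $\tau_0$.

There $Y(me_1+ne_2,e_2)=(nc-md)/Z_0(v)$, and so
\[
\frac{Y_{12}}{Y_{22}}=\frac{j-d/c}{k}=\frac1{kr}\left(jr-r'+\frac{\deg v}{H\cdot\xi+\lambda H^2r}\right).
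\]
By \eqref{eq:lambda} this lies in $(0,1)$. As $t\to\infty$, the ratio $\zeta=Z_{\sigma'}(P)/Z_{\sigma'}(Q)$ converges to a limit with imaginary part $-(b-\kappa d)/c<0$. By \eqref{eq:Y}, $Y$ is positive definite and $Y_{11}/Y_{22}\to\infty$. So the bases are reduced once $t$ is large.
\end{proof}

In particular, Corollary~\ref{cor:sheaves} follows from Theorem~\ref{thm:main}(3). To deform $\cN_H(v)$, we identify it with an ordinary moduli space of sheaves, by the usual argument for suitable polarizations \cite[\S5.3]{HL}.

\begin{lemma}\label{lem:suitable}
Suppose that $(r,\xi)$ is primitive in $\ZZ\oplus\NS(S)$, and let $h>0$ satisfy $8h>r^2H^2\deg v$. Then $\cN_H(v)$ is the moduli space of Gieseker semistable sheaves of class $v$ for the polarization $H+h[S]$, and all of them are slope stable.
\end{lemma}

\begin{proof}
The hypothesis implies that slope semistable sheaves of class $Q$ on $S$ are slope stable. Let $F$ be torsion-free of class $v$. For a saturated subsheaf $F'$ with $0<\rk F'<r$, write
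\[
r\,c_1(F')-(\rk F')\,c_1(F)=\alpha+m[S],\qquad\alpha\in\NS(S).
\]
The slopes of $F'$ and $F$ on the general fiber are compared by the sign of $\alpha\cdot H$. On $X$ they are compared by the sign of $mH^2+2h\,\alpha\cdot H$.

Suppose $F$ is slope semistable and the latter number is zero. Then $F'$ and $F/F'$ are semistable. The Bogomolov inequality for these two sheaves, with $H'=H+2h[S]$, gives
\[
\frac{4h(\alpha\cdot H)^2}{H^2}=-(\alpha+m[S])^2\cdot H\leq\frac{r^2}2\deg v .
\]
In the given range of $h$ this forces $\alpha\cdot H=0$. So that range contains no wall with $\alpha\cdot H\neq0$.

If $F$ is semistable for some such $h$, no subsheaf has $\alpha\cdot H>0$, since increasing $h$ would produce such a wall. Hence $F\in\cN_H(v)$. Conversely, if $F\in\cN_H(v)$ then always $\alpha\cdot H<0$. So $F$ is slope stable for very large $h$, and therefore throughout the range.
\end{proof}

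\section{Putting in the curve counts}

We now prove Theorem~\ref{thm:main}(3). Let $v$ be primitive and quarter-BPS. By part (2), we may assume that the span of $Q$ and $P$ is positive semidefinite. By part (1), $\Err(v)$ is invariant under $\mathcal G$. We reach rank one by alternating autoequivalences and deformations, as Mukai and Yoshioka did for sheaves on $K3$ surfaces.

Whenever $r>0$, semidefiniteness implies $\deg v\neq0$ for every $H$. Otherwise the Hodge index theorem would give $rP-r'Q=(0,0,m)$ with $m\neq0$, an isotropic vector which is not orthogonal to $Q$.

\subsection{Making $(r,\xi)$ primitive}

By the theory of elementary divisors, we may use $\mathrm{SL}(\Gamma)$ to arrange that $Q$ and a rational multiple of $P$ are part of a basis of $\Lambda$. Then $Q+kP$ is primitive for every $k$. So we may also assume $Q^2\neq0$, unless the span of $Q$ and $P$ is totally isotropic, in which case $\rk\NS(S)\geq2$.

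The twist $T_{\O_S}$ acts by $(r,\xi,s)\mapsto(-s,\xi,-r)$. Combining it with a line bundle twist, we may assume $r\neq0$. We claim that after twisting by a line bundle $\ell$, which replaces $\xi$ by $\xi+r\ell$, the pair $(\xi,s)$ is primitive.
\begin{itemize}
\item Suppose $Q^2\neq0$. A prime dividing $\xi$ and $s$ divides $Q^2$ and not $r$. There are finitely many such primes, and we choose $\ell$ so that none of them divides $\xi+r\ell$.
\item Suppose $\rk\NS(S)\geq2$, and let $g$ be the divisibility of $(r,\xi)$. Choose $\ell$ so that $(\xi+r\ell)/g$ is primitive. A prime dividing the new $\xi$ then divides $r$, so it does not divide the new $s$.
\end{itemize}
Applying $T_{\O_S}$ makes $(r,\xi)$ primitive. If the new rank is zero, then $\xi$ is primitive, and one more line bundle twist followed by $T_{\O_S}$ makes the rank non-zero without changing $\xi$. After a shift, $r>0$.

Choose a $Q$-generic polarization $H$. By Proposition~\ref{prop:sheaves} we may assume $\deg v>0$, and then $\Err(v)$ is the difference of the two sides of \eqref{eq:sheaves}.

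\subsection{Deforming $S$}

Let $\Pi\subset\NS(S)$ be the saturation of the span of $H,\xi,\xi'$. Take an algebraic family of $\Pi$-polarized $K3$ surfaces over a smooth connected base, versal at $S$, on which $H$ is ample. After removing a proper closed subset of the base, $H$ is $Q$-generic on every fiber.

Hotchkiss and Perry \cite[Corollary~15.7]{HP} prove that, in such a family, the reduced invariant of a Gieseker moduli space is constant, provided that there are no strictly semistable sheaves and the quotient by $A$ is Deligne-Mumford. Their invariant is the degree of the virtual class of a symmetric obstruction theory, so it is the Behrend weighted Euler characteristic. By Lemmas~\ref{lem:suitable} and~\ref{lem:stabilizers}, this applies to the left side of \eqref{eq:sheaves}. The right side is clearly constant. Hence $\Err(v)$ is the same for every fiber.

\begin{lemma}
There is a fiber $S'$ such that $\NS(S')$ has the hyperbolic plane $U$ as an orthogonal summand, and such that $Q\cdot y=1$ for some $y$ in the algebraic Mukai lattice of $S'$.
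\end{lemma}

\begin{proof}
Let $M=\Pi^\perp\subset H^2(S,\ZZ)$. It has rank at least $19$, and $M^*/M$ is generated by at most three elements. So $M$ contains a rank two sublattice $T_0$ which is primitive in $M^*\cong H^2(S,\ZZ)/\Pi$.

The elements of $\mathrm{SL}(M)$ preserving $M^*$ form a subgroup of finite index. Such a subgroup has dense orbits on the Grassmannian of planes in $M_\RR$ \cite[Lemma~8.5]{Mos}. Hence some translate $T$ of $T_0$ spans a plane as close as we like to the period plane of $S$. By the local Torelli theorem, $T$ is the transcendental lattice of a fiber $S'$.

The lattice $\NS(S')$ has rank $20$ and its discriminant group has at most two generators, so it splits off $U$ \cite[Corollary~1.13.5]{Nik}. Since $T$ is primitive in $M^*$, the lattice $\Pi\oplus T$ is primitive in $H^2(S',\ZZ)$. Hence $\ZZ Q\oplus T$ is primitive in the unimodular lattice $H^*(S',\ZZ)$. So there is a $y$ with $y\cdot Q=1$ and $y\cdot T=0$.
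\end{proof}

\subsection{Reduction to rank one}

Replace $S$ by $S'$. Now $\Lambda=U\oplus\NS(S)$ contains two orthogonal hyperbolic planes. The vectors $Q$ and $(1,0,-Q^2/2)$ have the same square, and each pairs to $1$ with some element of $\Lambda$. By Eichler's criterion \cite[Proposition~3.3]{GHS}, they are related by a product of Eichler transvections along the isotropic vectors $(0,0,1)$ and $(1,0,0)$. These are induced by line bundle twists and their conjugates by $T_{\O_S}$.

After a further twist by a line bundle from $E$, we may therefore assume
\[
Q=(1,0,1-d),\qquad P=(0,-\beta,-n).
\]
Semidefiniteness gives $d\geq1$, $\beta^2\geq0$ and $\deg v=H\cdot\beta\neq0$. If $H\cdot\beta<0$, then $\Err(v)=0$ by Proposition~\ref{prop:sheaves}. If $H\cdot\beta>0$, then $\beta$ is effective. In that case the sum in \eqref{eq:sheaves} runs over $u=(0,\beta,n)/k$ with $k|(\beta,n)$, and Theorem~\ref{thm:rank1} says that the two sides of \eqref{eq:sheaves} agree. So $\Err(v)=0$ again. This completes the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:sheaves}.\qed

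\section{Prospects for divisible classes}

We have not proved Conjecture~\ref{conj} when $v$ is divisible and the span of $Q$ and $P$ is positive semidefinite. For each such class, Theorem~\ref{thm:main}(1) leaves one unknown rational number $\Err(v)$. Our method does not reach it, for two reasons.
\begin{enumerate}
\item Deformations and autoequivalences preserve divisibility, so they never take $v$ to rank one.
\item By Proposition~\ref{prop:jump}, a quarter-BPS invariant never appears as a factor in the jump of another invariant. So it cannot be extracted from the wall-crossing of a primitive class.
\end{enumerate}

The shape of the formula suggests where to look. Sublattices of finite index in $\ZZ^2$ classify the unramified covers of a torus, and $1/[\Gamma:L]$ is the weight that such a cover carries in Gromov-Witten theory.

\begin{question}
Is there a decomposition of $\DT_\tau(v)$, defined geometrically and indexed by the sublattices $L\subset\Gamma$ with $v\in\Lambda\otimes L$, which realizes the individual terms of $\Ig_\tau(v)$?
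\end{question}

\end{document}
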